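\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tang}{\mathsf{T}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Delayed regularity for curve shortening flow]{Delayed regularity for curve shortening flow via the isoperimetric profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the delayed regularity principle proposed by Sobnack and Topping, for closed curves and for curves with asymptotically straight ends: If two disjoint embedded solutions of curve shortening flow bound a region of area $A$, then after time $A/\pi$ the curvature of each is controlled by the geometry of the other. The curve being estimated may initially be arbitrarily long and wind arbitrarily often. The proof compares an isoperimetric profile with an explicit model built from the heat equation. We apply the result to show that the level-set flow of every compact connected subset of the plane is instantly smooth.
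\end{abstract}

\maketitle

\section{Introduction}

A family of plane curves $\gamma_t$, parametrized by $X(\cdot,t)$, moves by curve shortening flow if
\begin{equation}\label{eq:CSF}
\frac{\partial X}{\partial t}=X_{ss},
\end{equation}
where $s$ is arc length. By the theorems of Gage and Hamilton \cite{GH} and Grayson \cite{Gr}, a closed embedded solution stays smooth and embedded until its enclosed area, which decreases at rate $2\pi$, is used up. However, the smoothing is not uniform over initial curves. A long thin spike of area $A$ is consumed from its tip at rate $\pi$, so it carries very large curvature until about time $A/\pi$. Our aim is to show that for a curve lying on one side of a given solution, with area $A$ between them, this is the longest possible wait.

This was proposed as a general principle by Sobnack and Topping \cite{ST1}: When two solutions bound a region of area $A$, the regularity of either should control that of the other from time $A/\pi$ onwards. They proved such estimates for graphs over a line, and showed that none can hold before that time. In \cite{ST2} they found a Harnack inequality relating swept area to turning angle, and used it to give an explicit time by which a curve with radial ends becomes a graph. These arguments lead to a graphical description of the curve, which is not available in general. To our knowledge the principle has remained open for closed curves, and for non-graphical curves beside a curved reference solution.

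We use the method of Andrews and Bryan \cite{AB}, which develops an isoperimetric estimate of Hamilton \cite{Ha}. They showed that the isoperimetric profile of either side of the curve satisfies a parabolic differential inequality, compared it with the profiles of model solutions, and read off curvature bounds from its behaviour at small area. They also observed that initial lower bounds for the profiles of order $\sqrt a$ at small area $a$ give curvature bounds at positive times. The starting point here is that their inequality contains a transport term, which carries information towards $a=0$ at speed exactly $\pi$. It can therefore be applied when nothing is known about the initial profile on a whole interval $[0,A]$.

The main result is Theorem \ref{thm:main}. It says that if $\gamma_t$ and $\Gamma_t$ are disjoint and bound area $A$, then at any time $T>A/\pi$ the curvature of $\gamma_T$, and all its derivatives, are bounded in terms of $T$, $\pi T-A$ and the chord-arc constant of $\Gamma$. For closed curves the bound also involves the length of $\Gamma_0$ and the area remaining inside the inner curve. For bending towards $\Gamma$ the bound is explicit, and of order $\sqrt T/(\pi T-A)$ near the critical time. For bending away from $\Gamma$ we make no attempt to find the best rate. Non-compact curves are assumed to have asymptotically straight ends, though this assumption does not enter the constants.

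Two new points arise. First, our comparison profile is not concave, so extremal regions need not be connected. It turns out that additional components only improve the differential inequality. Second, the hypothesis gives no information about the profile on the side of $\gamma$ away from $\Gamma$. We deal with that side by a chord-arc comparison of the kind introduced by Huisken \cite{Hu} and refined in \cite{AB2}, started from a comparison function which is nowhere positive.

The final section concerns rough initial data. Lauer \cite{La} proved that the level-set flow of a compact, connected, locally connected set in the plane is smooth at positive times, and Lam and Lauer \cite{LL} treated the topologist's sine curve, which is not locally connected. Theorem \ref{thm:levelset} removes the assumption of local connectedness altogether.

\section{Notation and preliminary results}

By a \emph{solution} on $[0,T]$ we mean a smooth family of embedded curves satisfying \eqref{eq:CSF}, of one of two kinds. A \emph{closed} solution is parametrized anticlockwise by $S^1$. A solution with \emph{straight ends} is a proper map $X:\RR\times[0,T]\to\RR^2$ whose unit tangent $\tang$ converges at the two ends, uniformly in $t$, to constant vectors $e_+$ and $e_-$ with $e_+\neq-e_-$. We write $|\cdot|$ for the area of a region or the length of a curve.

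The \emph{chord-arc constant} of a curve is the supremum of the ratio of intrinsic to Euclidean distance between its points. For any solution it is bounded on $[0,T]$. For closed solutions it never exceeds $\pi/2$ times its initial value \cite{Hu}.

A \emph{side} of $\gamma$ is a component $D$ of $\RR^2\setminus\gamma$. We let $n$ be the unit normal pointing into $D$, and define the curvature $k$ relative to $D$ by $X_{ss}=kn$. We say that $D$ satisfies the \emph{disc condition with radius $r$} if $B_r(X+rn)\subset D$ at every point of $\gamma$. In that case $k\leq 1/r$, and the normal segments $\{X+\sigma n:0<\sigma\leq r/2\}$ are pairwise disjoint. Since $1-k\sigma\geq\frac12$ along them,
\begin{equation}\label{eq:collar}
\text{the segments based on }S\subset\gamma\text{ cover area at least }r|S|/4.
\end{equation}
In particular, for every disc $B_R$ of radius $R$,
\begin{equation}\label{eq:locallength}
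|\gamma\cap B_R|\leq 4\pi(R+r)^2/r.
\end{equation}

For a measurable set $K\subset D$ we denote by $P(K)$ its perimeter relative to $D$, which does not count the part of $\partial K$ lying in $\gamma$.

\begin{lemma}\label{lem:isop}
Let $\Lambda\geq1$. Suppose that any two points of $\gamma$ at Euclidean distance $d<\eps$ have intrinsic distance at most $\Lambda d$. If $D$ is a side of $\gamma$, and $K\subset D$ has $P(K)<\eps$, then
$$
\min\{|K|,|D\setminus K|\}\leq\Lambda^2P(K)^2/\pi .
$$
\end{lemma}

\begin{proof}
By approximation we may assume that the relative boundary of $K$ is a locally finite disjoint union of smooth loops and arcs with endpoints on $\gamma$, of lengths $x_i$. Close up each arc with a shortest piece of $\gamma$. This gives Jordan curves of length at most $2\Lambda x_i$, enclosing regions $W_i$ of area at most $\Lambda^2x_i^2/\pi$. The function $\chi_K+\sum\chi_{W_i}$ has no jumps modulo $2$ in the connected set $D$. Hence either $K$ or $D\setminus K$ lies in $\bigcup W_i$, up to a null set.
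\end{proof}

A short cut divides $D$ into two pieces, and we need a way to say which piece has been cut off.

\begin{definition}\label{def:S}
Let $D_t$ be a continuously chosen side of a solution, and let $\eps>0$. If $D_t$ is unbounded, $\cS_t$ is the class of sets $K\subset D_t$ of finite area with $P(K)<\eps$.

If $D_t$ is bounded, an \emph{$\eps$-core} is a family of regions $V_t\subseteq D_t$, enclosed by a smooth family of simple closed curves, such that every $K\subset D_t$ with $P(K)<\eps$ covers either less than $\frac14$ or more than $\frac34$ of the area of $V_t$. Given an $\eps$-core, $\cS_t$ is the class of those $K$ with $P(K)<\eps$ which cover less than $\frac14$.
\end{definition}

Whenever $\cS_t$ is used for a bounded side, an $\eps$-core is part of the hypotheses. An estimate $|K|\leq\Phi(P(K),t)$ on $\cS_t$ is a lower bound for the isoperimetric profile, written in terms of the inverse function. This form is convenient because a profile which vanishes on $[0,A]$ corresponds simply to $\Phi(0,t)=A$.

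\section{A comparison theorem for regions with short boundary}

In this section we show that upper bounds for area in terms of relative perimeter are preserved if they satisfy a differential inequality. The variational argument follows \cite{AB}, but no concavity is assumed.

\begin{theorem}\label{thm:comparison}
Let $\Phi:[0,\eps)\times[0,T]\to[0,\infty)$ be smooth, with $\Phi(x,t)\to\infty$ uniformly in $t$ as $x\to\eps$. Assume that for $x>0$,
\begin{equation}\label{eq:PDE}
\Phi_x\geq\frac{x}{\pi}\qquad\text{and}\qquad \Phi_t\geq\frac{x^2\Phi_{xx}}{\Phi_x^2}-\pi .
\end{equation}
If $|K|\leq\Phi(P(K),0)$ for all $K\in\cS_0$, then $|K|\leq\Phi(P(K),t)$ for all $t\in[0,T]$ and all $K\in\cS_t$.
\end{theorem}

\begin{proof}
Fix $\eta>0$ and set
$$
Q(K,t)=|K|-\Phi(P(K),t)-\eta(1+t).
$$
It is enough to show that $Q$ is always negative. Suppose not, and let $t_0$ be the infimum of the times $t$ for which $Q(K,t)\geq0$ for some $K\in\cS_t$.

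\begin{lemma}[Existence of an extremal region]\label{lem:exist}
We have $t_0>0$, and $Q\leq0$ on $\cS_t$ for all $t\leq t_0$. There is $K\in\cS_{t_0}$ with $Q(K,t_0)=0$.
\end{lemma}

\begin{proof}
Take $t_j\to t_0$ and $K_j\in\cS_{t_j}$ with $Q(K_j,t_j)\geq0$. The areas $|K_j|$ are bounded, by Lemma \ref{lem:isop} if the side is unbounded. Hence $P(K_j)$ stays away from $\eps$. A subsequence converges locally in measure to a set $K$, which lies in $\cS_{t_0}$ by lower semicontinuity of perimeter and the definition of a core. If the side is bounded, it follows at once that $Q(K,t_0)\geq0$.

If the side is unbounded, choose $R_j\to\infty$ so slowly that $K_j'=K_j\cap B_{R_j}(0)$ converges to $K$ in measure, and so that the length of $K_j\cap\partial B_{R_j}(0)$ tends to zero. Put $K_j''=K_j\setminus K_j'$. Then $P(K_j')+P(K_j'')\leq P(K_j)+o(1)$. Far from the origin the curve is either absent or nearly straight, so the isoperimetric inequality for a half-plane gives $|K_j''|\leq P(K_j'')^2/2\pi+o(1)$. The first condition in \eqref{eq:PDE} implies
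$$
\Phi(x'+x'',t)\geq\Phi(x',t)+(x'')^2/2\pi .
$$
Thus $Q(K_j',t_j)\geq Q(K_j,t_j)-o(1)$, and again $Q(K,t_0)\geq0$.

The initial hypothesis now shows that $t_0>0$. Any set in $\cS_{t_0}$ can be approximated by bounded sets and carried to slightly earlier times by diffeomorphisms close to the identity. Since $Q<0$ at those times, we have $Q\leq0$ on $\cS_{t_0}$.
\end{proof}

Put $x=P(K)$. This is positive, because $Q<0$ for the empty set. From now on $\Phi$ and its derivatives are evaluated at $(x,t_0)$.

\begin{lemma}[First variation]\label{lem:first}
The set $K$ is a union of $m\geq1$ topological discs. Each is bounded by one piece of $\gamma_{t_0}$ and one circular arc meeting it orthogonally. All the arcs have curvature $H=1/\Phi_x$ with respect to the outward normal of $K$.
\end{lemma}

\begin{proof}
Since $\Phi$ is increasing in $x$, the set $K$ minimizes relative perimeter under small area-preserving perturbations. By the regularity theory for this problem (see \cite{Gru,SZ}), its relative boundary is a locally finite disjoint union of circles and of arcs orthogonal to $\gamma_{t_0}$, all with the same constant curvature $H$. Under a normal variation the first derivative of perimeter is $H$ times that of area, so maximality of $Q$ gives $H\Phi_x=1$. By \eqref{eq:PDE} we have $Hx\leq\pi$, which excludes full circles. An arc far out along a straight end has length close to $\pi/H$, so there are only finitely many arcs.

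Suppose that $D_{t_0}\setminus\bar K$ has more than one component. At most one of them is unbounded, or covers more than half of the core. Adding any other one to $K$ gives a set in $\cS_{t_0}$ with larger area and smaller perimeter, contradicting maximality. Therefore $D_{t_0}\setminus\bar K$ is connected. Each arc divides $D_{t_0}$ into two parts, and the part not containing $D_{t_0}\setminus\bar K$ is a component of $K$. It has finite area, so it is bounded and is a disc.
\end{proof}

Let $\Sigma$ be the sum of the values of $k$ at the $2m$ endpoints of the arcs.

\begin{lemma}[Second variation]\label{lem:second}
$\Phi_x\Sigma+Hx\leq x^2\Phi_{xx}/\Phi_x^2$.
\end{lemma}

\begin{proof}
Move all the arcs outwards with unit initial normal speed, keeping their endpoints on $\gamma_{t_0}$. Denote the area by $a$ and derivatives along the variation by dots. The second variation formula for arcs with free boundary \cite{SZ,AB} gives
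$$
\dot x=Hx,\qquad \ddot x-H\ddot a=-H^2x-\Sigma .
$$
Since $Q$ is at a maximum and $H\Phi_x=1$,
$$
0\geq\ddot a-\Phi_x\ddot x-\Phi_{xx}\dot x^2=\Phi_x(H^2x+\Sigma)-\Phi_{xx}H^2x^2,
$$
which is the stated inequality.
\end{proof}

\begin{lemma}[Time variation]\label{lem:time}
$\Phi_t+\eta\leq\Phi_x\Sigma+Hx-m\pi$.
\end{lemma}

\begin{proof}
Keep the circles containing the arcs fixed in the plane, and let $K_t$ be the region which they cut from $D_t$ for $t$ near $t_0$. The curve moves into $D_t$ with speed $k$ and is orthogonal to the arcs at time $t_0$. At that time, therefore,
$$
\frac{d}{dt}P(K_t)=-\Sigma,\qquad
\frac{d}{dt}|K_t|=-\int_{\partial K\cap\gamma_{t_0}}k\,ds=Hx-m\pi .
$$
The last equality is the Gauss--Bonnet formula for $m$ discs, each with two right-angled corners. By Lemma \ref{lem:exist} the derivative of $Q(K_t,t)$ at $t_0$ is non-negative, and the result follows.
\end{proof}

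Since $m\geq1$, Lemmas \ref{lem:second} and \ref{lem:time} together contradict \eqref{eq:PDE}. This proves Theorem \ref{thm:comparison}.
\end{proof}

\section{Model solutions from the heat equation}

For the profile $f$, which is inverse to $\Phi$, the case of equality in the second part of \eqref{eq:PDE} reads $f_t=f^2f''+\pi f'$. Apart from the transport term, this is a nonlinear diffusion equation which is classically known to be equivalent to the heat equation \cite{BK}. We need the following form of the equivalence.

\begin{proposition}\label{prop:heat}
Let $w(y,t)$ and $a(y,t)$ satisfy $w_y>0$, $w_t=w_{yy}$, $a_y=w$ and $a_t=w_y-\pi$. Define $\Phi$ by $\Phi(w(y,t),t)=a(y,t)$. Then for $x>0$,
$$
\Phi_x=\frac{w}{w_y}\qquad\text{and}\qquad\Phi_t=\frac{x^2\Phi_{xx}}{\Phi_x^2}-\pi .
$$
\end{proposition}

\begin{proof}
The first identity is the chain rule. It gives $x^2\Phi_{xx}/\Phi_x^2=w_y-ww_{yy}/w_y$, while $\Phi_t=a_t-\Phi_xw_t=w_y-\pi-ww_{yy}/w_y$.
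\end{proof}

Our model is a slow travelling wave which is overtaken by a fast one at time $T$. Suppose that $\mu=\eps/\sqrt T\leq\pi/2$, and set
$$
c_1=\frac{\mu}{\eps},\qquad c_2=\frac{2\pi-\mu}{\eps},\qquad E_i=\frac12\exp\left(-c_iy-c_i^2(T-t)\right).
$$
The functions
\begin{align*}
w&=\eps(1-E_1-E_2),\\
a&=\eps\left(y+\frac{E_1-\frac12}{c_1}+\frac{E_2-\frac12}{c_2}\right)+\pi(T-t)
\end{align*}
satisfy the hypotheses of Proposition \ref{prop:heat}. For each $t$, the function $w$ increases from $-\infty$ to $\eps$. We obtain a smooth function $\Phi$ on $[0,\eps)\times[0,T]$, which tends uniformly to infinity as $x\to\eps$.

\begin{proposition}\label{prop:model}
This function $\Phi$ satisfies the hypotheses of Theorem \ref{thm:comparison}, and
\begin{align}
\Phi(x,0)&\geq\pi T-2\eps\sqrt T&&\text{for }0\leq x<\eps;\label{eq:initial}\\
\Phi(x,T)&\leq\frac{x^2}{2\pi}+\frac{4x^3}{3\pi\eps}&&\text{for }0\leq x\leq\eps/4.\label{eq:final}
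\end{align}
\end{proposition}

\begin{proof}
Let $y_0(t)$ be the zero of $w(\cdot,t)$, so that $E_1+E_2=1$ there. Because $c_2>c_1$, the inequality $E_2>\frac12$ would force $E_1>\frac12$. Thus $E_2\leq\frac12\leq E_1$ at $y_0$, and
$$
w_y=\mu E_1+(2\pi-\mu)E_2\leq\pi
$$
at that point. As $w_y$ decreases in $y$, the same bound holds for $y\geq y_0$. This gives $\Phi_x\geq x/\pi$. It also gives $\frac{d}{dt}\Phi(0,t)=w_y(y_0,t)-\pi\leq0$. Since $y_0(T)=0$ and $\Phi(0,T)=0$, we conclude that $\Phi\geq0$.

At $t=0$ and $y=y_0$, the bound $E_1\leq1$ says that $y_0\geq-c_1T-(\log2)/c_1$. Using $E_1\geq\frac12$, $E_2\geq0$ and $2\pi-\mu\geq3\mu$, we find
$$
\Phi(0,0)\geq\pi T-\mu T-\frac{\eps^2}{\mu}\left(\log2+\frac16\right).
$$
This implies \eqref{eq:initial}, because $\mu T=\eps^2/\mu=\eps\sqrt T$.

At $t=T$ and $y\geq0$, the numbers $\frac12-E_i$ are non-negative and have sum $x/\eps$. Hence $w_y\geq\pi(1-2x/\eps)$. For $x\leq\eps/4$ this gives $\Phi_x\leq\frac{x}{\pi}(1+4x/\eps)$, and \eqref{eq:final} follows by integration.
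\end{proof}

\section{Curvature bound on the side facing the reference curve}

The model yields a smoothing estimate for one side of a single solution.

\begin{theorem}\label{thm:oneside}
Let $D_t$ be a side of a solution on $[0,T]$, and let $\eps>0$. If
$$
|K|\leq\pi T-2\eps\sqrt T\qquad\text{for every }K\in\cS_0,
$$
then $D_T$ satisfies the disc condition with radius $\eps/30$.
\end{theorem}

\begin{proof}
Taking $K$ empty shows that $\eps/\sqrt T\leq\pi/2$. By Theorem \ref{thm:comparison} and Proposition \ref{prop:model}, every $K\in\cS_T$ with $x=P(K)\leq\eps/4$ satisfies
\begin{equation}\label{eq:cubic}
|K|\leq\frac{x^2}{2\pi}+\frac{4x^3}{3\pi\eps}.
\end{equation}
First apply this to $K=D_T\cap B_\sigma(p)$, with $p\in\gamma_T$ and $\sigma\to0$. Here $x=\pi\sigma-k(p)\sigma^2+o(\sigma^2)$ and $|K|=\frac\pi2\sigma^2-\frac13k(p)\sigma^3+o(\sigma^3)$, so that
$$
|K|=\frac{x^2}{2\pi}+\frac{2k(p)}{3\pi^3}x^3+o(x^3).
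$$
Therefore $k\leq2\pi^2/\eps<30/\eps$ everywhere on $\gamma_T$.

Next consider the circular arcs in the unit disc which meet its boundary orthogonally. An arc of radius $\rho$ turns through the angle $\vartheta=\pi-2\arctan\rho$, and has length $x=\vartheta\rho\leq2$. Since $\rho\geq x/\pi$, we have $\vartheta\leq\pi-x/2$. By the first variation formula, the smaller area $a$ cut off by the arc satisfies
$$
\frac{da}{dx}=\rho=\frac{x}{\vartheta}\geq\frac x\pi\left(1+\frac{x}{2\pi}\right).
$$
After integrating and scaling, we see that an orthogonal arc of length $x$ in a disc of radius $R$ leaves area at least $x^2/2\pi+x^3/(6\pi^2R)$ on each side. This includes the limiting case of a diameter.

Suppose now that the largest disc in $D_T$ tangent to $\gamma_T$ at some point $p$ has radius $R<\eps/30$. Since $k(p)<1/R$, its boundary meets $\gamma_T$ at a second point $q$. The orthogonal arc from $p$ to $q$ in this disc has length $x\leq2R<\eps/4$. It divides $D_T$ into two parts, one of which belongs to $\cS_T$. That part contains one of the two pieces of the disc, so \eqref{eq:cubic} gives $1/(6\pi^2R)\leq4/(3\pi\eps)$. Thus $R\geq\eps/8\pi>\eps/30$, a contradiction.
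\end{proof}

We now introduce the reference curve. Two disjoint solutions $\gamma_t$ and $\Gamma_t$ on $[0,T]$ form a \emph{pair} if either both are closed and one encloses the other, or both have straight ends and the region between them initially has finite area. Denote the region between them by $U_t$. Its area is independent of $t$. For closed curves this holds because both enclosed areas decrease at rate $2\pi$. For straight ends, the area between two distant cross-sections changes at a rate given by the differences of the tangent angles there, and these tend to zero.

We fix the following data for a pair:
\begin{itemize}
\item an upper bound $A$ for $|U_t|$;
\item an upper bound $\Lambda$ for the chord-arc constant of $\Gamma_t$ on $[0,T]$;
\item in the closed case, a lower bound $A_0>0$ for the area enclosed by the inner curve at time $T$. For straight ends we put $A_0=\infty$.
\end{itemize}
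From now on $D_t$ is the side of $\gamma_t$ which contains $\Gamma_t$.

\begin{corollary}\label{cor:near}
For $A/\pi<t\leq T$, the side $D_t$ satisfies the disc condition with radius
$$
r(t)=\frac1{30}\min\left\{\frac{\pi t-A}{4\sqrt t},\ \frac{\sqrt{\pi t-A}}{\Lambda},\ \frac{\sqrt{A_0}}{2\Lambda}\right\}.
$$
\end{corollary}

\begin{proof}
Fix $t$ and put $\eps=30r(t)$. For $t'\in[0,t]$ let $V_{t'}$ be the side of $\Gamma_{t'}$ which does not contain $\gamma_{t'}$. If $K\subset D_{t'}$ has $P(K)<\eps$, then $K\cap V_{t'}$ has perimeter less than $\eps$ relative to $V_{t'}$. By Lemma \ref{lem:isop}, either $K\cap V_{t'}$ or $V_{t'}\setminus K$ has area at most $\Lambda^2\eps^2/\pi$. If the side is bounded, this is less than $A_0/4$, so the regions $V_{t'}$ form an $\eps$-core. In all cases, every $K\in\cS_0$ satisfies
$$
|K|\leq|U_0|+|K\cap V_0|\leq A+\frac{\Lambda^2\eps^2}{\pi}\leq\pi t-\frac{\pi t-A}{2}\leq\pi t-2\eps\sqrt t .
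$$
Now apply Theorem \ref{thm:oneside} on $[0,t]$.
\end{proof}

\section{A chord-arc estimate from the disc condition}

The other side of $\gamma_t$ may still have arbitrarily narrow necks when Corollary \ref{cor:near} first applies. In this section we show that they open immediately.

Assume that $\pi T-A\geq\delta>0$. We call a positive constant \emph{controlled} if it depends only on $\delta$, $A_0$, $\Lambda$, an upper bound for $T$ and, in the closed case, an upper bound for $|\Gamma_0|$. By Corollary \ref{cor:near} there is a controlled $r\leq1$ such that $D_t$ satisfies the disc condition with radius $r$ for all $t$ in $I=[T-\delta/2\pi,T]$.

\begin{lemma}\label{lem:length}
There is a controlled $L_0$ with the following property for all $t\in I$. If $\gamma_t$ is closed, then $|\gamma_t|\leq L_0$. If $\gamma_t$ has straight ends, then every arc of $\gamma_t$ whose endpoints are at distance at most $1$ has length at most $L_0$.
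\end{lemma}

\begin{proof}
If $\gamma_t$ encloses $\Gamma_t$, then $|D_t|\leq|\Gamma_0|^2/4\pi+A$, and we use \eqref{eq:collar}. If $\Gamma_t$ encloses $\gamma_t$, then $\gamma_t$ lies in a disc of radius $|\Gamma_0|$, and we use \eqref{eq:locallength}.

Suppose that the ends are straight. Call $p\in\gamma_t$ \emph{near} if its normal segment of length $r/2$ into $D_t$ meets $\Gamma_t$, and let $\phi(p)$ be the first point where it does so. The segments based at all other points lie in $U_t$, so those points have total length at most $4A/r$ by \eqref{eq:collar}. The segments from $p$ to $\phi(p)$ are disjoint cross-cuts of the topological strip $U_t$. Hence $\phi$ is monotone.

Given an arc as in the statement, extend it by at most $4A/r+1$ at each end so that its endpoints $p'$ and $q'$ are near. Then $|\phi(p')-\phi(q')|\leq8A/r+4$, and the arc of $\Gamma_t$ between these two points is at most $\Lambda$ times as long. By monotonicity, every near point between $p'$ and $q'$ lies within distance $r$ of that arc, and so in a disc of controlled radius. The total length of these points is controlled by \eqref{eq:locallength}.
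\end{proof}

\begin{proposition}\label{prop:chordarc}
There are controlled constants $\tau\leq\delta/4\pi$, $d_0$ and $\Lambda_1$ such that for $t\in[T-\tau,T]$, any two points of $\gamma_t$ at Euclidean distance $d<d_0$ have intrinsic distance at most $\Lambda_1d$.
\end{proposition}

\begin{proof}
For an arc of $\gamma_t$ running forwards from $p$ to $q$, write $\ell$ for its length and $d$ for the distance between its endpoints. We first choose $\tau$ and $d_0$, and select one arc for each pair of nearby points. We write $t_1=T-2\tau$.

For straight ends, take $\tau=\delta/4\pi$ and $d_0=r$, and call an arc \emph{admissible} if $d<d_0$.

In the closed case, set $R=A_0/L_0$, $\tau=\min\{\delta/4\pi,R^2/8\}$ and $d_0=\min\{r,R/2\}$. The inradius of a Jordan domain is at least its area divided by its perimeter \cite{Os}, so $\gamma_{t_1}$ encloses a disc $B_R(z)$. By comparison with a shrinking circle, $\gamma_t$ encloses $B_{R/2}(z)$ for all $t\in[t_1,T]$. Call an arc \emph{admissible} if $\ell\leq|\gamma_t|$, $d<d_0$, and the loop formed by the arc and its chord has winding number at most zero about $z$. The chord misses $z$, so this winding number is locally constant. It equals one when $\ell=|\gamma_t|$. The winding numbers of two complementary arcs have sum one, so exactly one of the two is admissible when $d<d_0$.

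In both cases, admissible arcs have $\ell\leq L_0$, and an admissible arc with $\ell>0$ remains admissible under small changes of $p$, $q$ and $t$. A limit of admissible arcs with $d\leq d_0/2$ is admissible.

Choose $\lambda>0$ so that $\E^{3\lambda^2\tau}\geq1+\E^{\lambda L_0}$, and define
$$
f(\ell,t)=\eta\left(\E^{3\lambda^2(t-t_1)}\sinh(\lambda\ell)-\frac{\sinh(\lambda L_0)}{L_0}\,\ell\right).
$$
Here $\eta>0$ is a controlled constant, small enough that $f_\ell\leq\frac12$ and $f\leq d_0/2$ on $[0,L_0]\times[t_1,T]$. The function $f$ is convex in $\ell$ and vanishes at $\ell=0$, so $f_\ell>0$ wherever $f>0$. Moreover, for $0<\ell\leq L_0$,
$$
f(\ell,t_1)\leq0,\qquad f_t<4f_{\ell\ell},\qquad f(\ell,t)\geq\eta\lambda\ell\quad\text{if }t\geq t_1+\tau .
$$
It therefore suffices to prove that $d>f(\ell,t)$ for all admissible arcs with $\ell>0$ and $t\in[t_1,T]$.

This inequality holds at $t=t_1$. Since $f\leq\ell/2$, it also holds for all sufficiently short arcs, and for all arcs sufficiently far along a straight end. If it ever fails, there is consequently a first time at which $d=f(\ell,t)$ for some admissible arc with $\ell>0$. Let $\omega$ be the unit vector from $p$ to $q$ for this arc. Varying the endpoints separately gives
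$$
\langle\omega,\tang(p)\rangle=\langle\omega,\tang(q)\rangle=f_\ell\in(0,\tfrac12].
$$
So the chord makes an angle of at least $\pi/3$ with the curve at each end. If it pointed into $D_t$ at one end, then since $d<r$ the other end would lie in the open tangent disc of radius $r$, which is impossible. Hence it points away from $D_t$ at both ends. This means that the components of $\tang(p)$ and $\tang(q)$ orthogonal to $\omega$ are opposite, so $\tang(p)+\tang(q)$ is parallel to $\omega$.

Now move $p$ backwards and $q$ forwards at unit speed. The second derivative of $d-f$ is non-negative, which gives
$$
\langle\omega,X_{ss}(q)-X_{ss}(p)\rangle\geq4f_{\ell\ell}.
$$
The left side is $\partial_td$, and $\partial_t\ell=-\int_p^qk^2\,ds$. Therefore
$$
\partial_t(d-f)\geq4f_{\ell\ell}-f_t+f_\ell\int_p^qk^2\,ds>0 .
$$
This is impossible at a first time of equality.
\end{proof}

\section{Proof of the delayed regularity principle}

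We can now apply Theorem \ref{thm:oneside} a second time, to the other side of the curve.

\begin{theorem}\label{thm:main}
Let $\gamma_t$ and $\Gamma_t$, $0\leq t\leq T$, be disjoint embedded solutions of \eqref{eq:CSF}, which are either closed and nested, or have straight ends. Suppose that the region between them has area at most $A$, that $\Gamma_t$ has chord-arc constant at most $\Lambda$, and that
$$
\pi T-A\geq\delta>0 .
$$
In the closed case, suppose also that the inner curve encloses area at least $A_0>0$ at time $T$.

Then there are constants $C_j$, depending only on $j$, $\delta$, $\Lambda$ and an upper bound for $T$, and in the closed case on $A_0$ and an upper bound for $|\Gamma_0|$, such that:
\begin{enumerate}
\item both sides of $\gamma_T$ satisfy the disc condition with radius $1/C_0$;
\item $|\partial_s^jk|\leq C_j$ on $\gamma_T$ for every $j\geq0$;
\item in the closed case, $|\gamma_T|\leq C_0$.
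\end{enumerate}
\end{theorem}

\begin{proof}
Corollary \ref{cor:near} gives (1) for the side $D_T$, and Lemma \ref{lem:length} gives (3). Let $D_t^*$ be the other side of $\gamma_t$. With the constants of Proposition \ref{prop:chordarc}, choose a controlled $\eps\leq d_0$ so small that
$$
\frac{\Lambda_1^2\eps^2}{\pi}<\min\left\{\frac{A_0}{4},\ \pi\tau-2\eps\sqrt\tau\right\}.
$$
Lemma \ref{lem:isop} applies to $\gamma_t$ for every $t\in[T-\tau,T]$. It shows that $D_t^*$, if bounded, is an $\eps$-core for itself on this interval. It also shows that every set in the class $\cS_{T-\tau}$ for this side has area at most $\pi\tau-2\eps\sqrt\tau$. Theorem \ref{thm:oneside}, applied on $[T-\tau,T]$, completes the proof of (1).

Statement (1) bounds $|k|$ at time $T$. The same argument, with $\delta/2$ in place of $\delta$, bounds $|k|$ at every time in $[T-\delta/2\pi,T]$. The interior estimates of Ecker and Huisken \cite{EH} then give (2).
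\end{proof}

\section{The level-set flow of a compact connected set}

Let $F_t$ denote the level-set flow \cite{ES,CGG} of a compact set $F\subset\RR^2$. We use two standard properties. First, if $F$ is a region bounded by finitely many disjoint smooth closed curves, then $F_t$ is the region bounded by their evolutions under \eqref{eq:CSF}, each curve being discarded after it has shrunk to a point. Second, if compact sets $F^j$ decrease to $F$, then $F_t=\bigcap_jF^j_t$. The second property follows from monotonicity under inclusion, since the sublevel sets of the solution starting from the distance to $F$ are the flows of the closed neighbourhoods of $F$.

\begin{theorem}\label{thm:levelset}
Let $F\subset\RR^2$ be compact and connected. Let $G_i$ be the bounded components of its complement, and put $\hat F=F\cup\bigcup_iG_i$. Then $F_t$ is empty for $t>|\hat F|/2\pi$. For $0<t<|\hat F|/2\pi$,
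$$
F_t=\bar\Omega_t\setminus\bigcup_{|G_i|>2\pi t}G_{i,t},
$$
where $\Omega_t$ and $G_{i,t}$ are the open regions enclosed by smooth closed embedded solutions of \eqref{eq:CSF}, with areas $|\hat F|-2\pi t$ and $|G_i|-2\pi t$.

If $|F|=0$ and there is exactly one $G_i$, then $F_t$ is a single smooth closed curve at these times. Otherwise the finitely many boundary curves are disjoint, and $F_t$ is a compact region with smooth boundary.
\end{theorem}

\begin{proof}
Since $F$ is connected, each $G_i$ is simply connected. By the Riemann mapping theorem it is the union of smooth Jordan domains $G_i^j$ with $\overline{G_i^j}\subset G_i^{j+1}$. In the same way, $\hat F$ is the intersection of smooth Jordan domains $\Omega^j$ with $\overline{\Omega^{j+1}}\subset\Omega^j$. Let $G^j_{i,t}$ and $\Omega^j_t$ be their evolutions. The sets $\overline{\Omega^j}\setminus\bigcup_{i\leq j}G_i^j$ decrease to $F$, so
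$$
F_t=\bigcap_j\overline{\Omega^j_t}\ \setminus\ \bigcup_i\bigcup_jG^j_{i,t}.
$$
This is empty for $t>|\hat F|/2\pi$. Also, $G^j_{i,t}$ is empty for all $j$ if $|G_i|\leq2\pi t$.

Fix $i$ and an interval $[t_1,t_2]\subset(0,|G_i|/2\pi)$. Choose $J$ so large that $|G_i\setminus G_i^J|<\pi t_1/2$ and $|G_i^J|>2\pi t_2$. For $j>J$, apply Theorem \ref{thm:main} with $\Gamma_t=\partial G^J_{i,t}$, $\gamma_t=\partial G^j_{i,t}$ and $A=\pi t_1/2$, at each time $T\in[t_1,t_2]$. The constants are independent of $j$ and $T$. Thus the lengths, the curvatures and their derivatives are uniformly bounded, and the disc conditions hold uniformly on both sides. Since the regions increase with $j$, their boundaries converge smoothly to a closed embedded solution. It encloses the region $G_{i,t}=\bigcup_jG^j_{i,t}$, which has area $|G_i|-2\pi t$.

The same argument applies to the decreasing family $\Omega^j_t$ on compact subintervals of $(0,|\hat F|/2\pi)$. In this case the reference curve $\partial\Omega^J_t$ is the outer one, and the inner curve encloses area at least $|\hat F|-2\pi t$. This produces $\Omega_t$ and proves the formula for $F_t$.

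The regions $G_{i,t}$ are pairwise disjoint and contained in $\Omega_t$. By the strong maximum principle, any two of the boundary curves which touch must coincide. This cannot happen for two different $G_{i,t}$. Comparing areas, $G_{i,t}=\Omega_t$ exactly when $|G_i|=|\hat F|$, that is, when $|F|=0$ and $G_i$ is the only bounded component.
\end{proof}

\begin{thebibliography}{CGG}

\bibitem[AB]{AB} B. Andrews and P. Bryan, \emph{A comparison theorem for the isoperimetric profile under curve-shortening flow}, Comm. Anal. Geom. \textbf{19} (2011), 503--539.

\bibitem[AB2]{AB2} B. Andrews and P. Bryan, \emph{Curvature bound for curve shortening flow via distance com\-par\-i\-son and a direct proof of Grayson's theorem}, J. Reine Angew. Math. \textbf{653} (2011), 179--187.

\bibitem[BK]{BK} G. Bluman and S. Kumei, \emph{On the remarkable nonlinear diffusion equation $(\partial/\partial x)[a(u+b)^{-2}(\partial u/\partial x)]-(\partial u/\partial t)=0$}, J. Math. Phys. \textbf{21} (1980), 1019--1023.

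\bibitem[CGG]{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. \textbf{33} (1991), 749--786.

\bibitem[EH]{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991), 547--569.

\bibitem[ES]{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. \textbf{33} (1991), 635--681.

\bibitem[GH]{GH} M. Gage and R. S. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. \textbf{23} (1986), 69--96.

\bibitem[Gr]{Gr} M. A. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. \textbf{26} (1987), 285--314.

\bibitem[Gru]{Gru} M. Gr\"uter, \emph{Boundary regularity for solutions of a partitioning problem}, Arch. Rational Mech. Anal. \textbf{97} (1987), 261--270.

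\bibitem[Ha]{Ha} R. S. Hamilton, \emph{Isoperimetric estimates for the curve shrinking flow in the plane}, Modern methods in complex analysis, Ann. of Math. Stud. \textbf{137}, Princeton Univ. Press, 1995, 201--222.

\bibitem[Hu]{Hu} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. \textbf{2} (1998), 127--133.

\bibitem[LL]{LL} C. Lam and J. Lauer, \emph{The level-set flow of the topologist's sine curve is smooth}, J. Geom. Anal. \textbf{29} (2019), 1019--1031.

\bibitem[La]{La} J. Lauer, \emph{A new length estimate for curve shortening flow and low regularity initial data}, Geom. Funct. Anal. \textbf{23} (2013), 1934--1961.

\bibitem[Os]{Os} R. Osserman, \emph{Bonnesen-style isoperimetric inequalities}, Amer. Math. Monthly \textbf{86} (1979), 1--29.

\bibitem[ST1]{ST1} A. Sobnack and P. M. Topping, \emph{Delayed parabolic regularity for curve shortening flow}, arXiv:2408.04049.

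\bibitem[ST2]{ST2} A. Sobnack and P. M. Topping, \emph{The Harnack inequality without convexity for curve shortening flow}, arXiv:2601.13767.

\bibitem[SZ]{SZ} P. Sternberg and K. Zumbrun, \emph{On the connectivity of boundaries of sets minimizing perimeter subject to a volume constraint}, Comm. Anal. Geom. \textbf{7} (1999), 199--220.

\end{thebibliography}

\end{document}
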